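\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\algo}[2]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}
\begin{center}\textbf{#1}\end{center}
\begin{description}#2\end{description}\end{minipage}}\end{center}}

\begin{document}
\title{\bf 2-Vertex-Connected Pieces and Even Directed Cycles\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to decide in deterministic $O(m+n)$ time whether a directed graph with $n$ vertices and $m$ edges has a directed cycle of even length. The algorithm of Robertson, Seymour and Thomas for this problem takes $O(n^3)$ time. Given a perfect matching, we also obtain linear-time algorithms for P\'olya's permanent problem, for finding a Pfaffian orientation of a bipartite graph, and for recognizing sign-nonsingular matrices. If no matching is given, the time is $(m+n)^{1+o(1)}$. Along the way, we decompose any strongly connected digraph into $2$-vertex-connected pieces in linear time. Equivalently, we compute the tight cut decomposition of a bipartite graph with a given perfect matching.
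\end{abstract}

\section{Introduction}

Throughout, $G=(V,E)$ is a digraph with $n$ vertices and $m$ edges, and its cycles are simple and directed. A \emph{weighting} gives each edge a weight $0$ or $1$, and weights are added modulo $2$. A weighting is \emph{odd} if every cycle has weight $1$. Thus $G$ has no cycle of even length exactly when the all-ones weighting is odd. We call $G$ \emph{$2$-vertex-connected} if $n\ge 3$ and $G$ is strongly connected after the deletion of any one vertex.

In an undirected graph, even cycles are detected by computing the biconnected components: there is none exactly when each component is an edge or an odd cycle. Digraphs have two well-studied analogues of biconnected components. One consists of the maximal $2$-vertex-connected subgraphs. The other consists of the maximal sets of pairwise $2$-vertex-connected vertices, which Georgiadis, Italiano, Laura and Parotsidis~\cite{GILP} compute in linear time. Neither retains the cycle structure. For example, both are trivial on a long directed cycle, whatever its parity. A third analogue does retain it. Whenever a vertex separates the digraph, we make two copies and \emph{contract} one side in each. We call the digraphs left at the end the \emph{pieces} of $G$. They correspond to the braces in Lov\'asz's tight cut decomposition~\cite{Lov87}; see also~\cite{Bowler,McC}.

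The even cycle problem is much harder in digraphs than in undirected graphs. It is equivalent to P\'olya's question from 1913~\cite{Pol} of when the signs in a $0/1$ matrix can be changed so that the determinant equals the original permanent. It is also equivalent to recognizing sign-nonsingular matrices, and to recognizing bipartite graphs that have a Pfaffian orientation~\cite{BMQ,ST,VY}. Its complexity was open for decades, until Robertson, Seymour and Thomas~\cite{RST} and McCuaig~\cite{McC} proved a structure theorem that places it in polynomial time. The algorithm of~\cite{RST} runs in $O(n^3)$ time. It computes the braces and then cuts them at \emph{trisectors}, which are certain sets of four vertices whose deletion leaves at least three components. Hegde~\cite{Heg} finds the analogous sets of three vertices in linear time, which leads to a quadratic search for trisectors. Hua, Li, Park and Saranurak~\cite{HLPS} list such sets in near-linear time when they are minimum vertex cuts, but trisectors need not be minimum cuts. We know of no earlier subquadratic algorithm for the even cycle problem, even in sparse digraphs.

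Here we give a deterministic $O(m+n)$-time algorithm, which is optimal. It finds an odd weighting of $G$ or reports that there is none, and it decides whether a given weighting is odd (Theorem~\ref{thm:main}). The results on matrices and Pfaffian orientations follow (Corollary~\ref{cor:polya}). We use the structure theorem and the overall plan of~\cite{RST}. Three obstacles stand between that plan and a linear bound.

\begin{itemize}
\item First, each contraction changes the digraph and duplicates edges, so finding one separation at a time costs $O(mn)$. We show that three rounds of simultaneous contractions give all the pieces. The rounds use dominators, reverse dominators and strong components, in the pattern introduced in~\cite{GILP}. The auxiliary graphs of~\cite{GILP} keep extra levels of the dominator tree in order to preserve pairwise connectivity. Ours are fully contracted, and the digraphs we end with are themselves $2$-vertex-connected.

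\item Second, all trisectors must be listed at once. Our tool is Korhonen's linear-time algorithm for lean tree decompositions~\cite{Kor}. Such a decomposition need not display a trisector, whose vertices may have degree three and may lie in no common bag. We prove that each trisector nevertheless cuts off two sets of bounded size in an auxiliary graph of some bag. A local search then finds it.

\item Third, the brace must be cut at all trisectors without a separate graph search for each. We turn the trisectors into cliques and show that a second lean decomposition displays all of them.
\end{itemize}

Section~\ref{sec:prelim} recalls the algorithmic tools. Section~\ref{sec:splits} relates odd weightings to contractions, and Section~\ref{sec:pieces} computes the pieces. Section~\ref{sec:braces} develops the properties of trisectors, and Section~\ref{sec:tri} lists them. Section~\ref{sec:main} completes the algorithm.

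\section{Dominators and tree decompositions}
\label{sec:prelim}

All algorithms are deterministic and run on a word RAM. Digraphs may have parallel edges but no loops, and loops created by a contraction are deleted. We write $G^R$ for the reverse of $G$.

Let $G$ be strongly connected, and fix a start vertex $s$. A vertex $u$ \emph{dominates} $v$ if no path from $s$ to $v$ avoids $u$. Domination is the ancestor relation of a tree $D(s)$, the \emph{dominator tree}, which can be built in linear time~\cite{AHLT,BGKRTW}. Let $d(v)$ be the parent of $v$ in this tree and $C(v)$ its set of children. We use the \emph{parent property}: the tail of any edge with head $v\ne s$ is a descendant of $d(v)$. Each vertex counts as its own descendant.

A \emph{separation} of an undirected graph is a partition $(I,S,J)$ of its vertices with no edge between $I$ and $J$. Its \emph{order} is $|S|$. We write $N(Y)$ for the set of vertices outside $Y$ that have a neighbor in $Y$. A \emph{tree decomposition} consists of a tree $T$ and a vertex set $\beta(t)$, the \emph{bag}, for each node $t$. Each edge must have both ends in some bag, and the bags containing any one vertex must form a nonempty subtree. The \emph{adhesion} of a tree edge $tt'$ is $\beta(t)\cap\beta(t')$. The \emph{branch} at $t$ towards $t'$ is the set of vertices outside $\beta(t)$ that occur in bags on the $t'$ side of this edge. The adhesion of a tree edge and its two branches form a separation.

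\begin{theorem}[Korhonen~\cite{Kor}]
\label{thm:lean}
For any undirected graph, one can compute in linear time a tree decomposition with the following properties.
\begin{enumerate}
\item[(T1)] Every adhesion has at most four vertices.
\item[(T2)] For every node $t$ and every separation $(I,S,J)$ of order at most four, one of $I\cup S$ and $J\cup S$ contains at most four vertices of $\beta(t)$.
\item[(T3)] No bag is contained in an adjacent bag.
\end{enumerate}
\end{theorem}

Korhonen computes a $k$-lean tree decomposition in linear time for each fixed $k$. For $k=5$ it satisfies (T1), and any two $5$-element subsets of one bag are joined by five disjoint paths, which gives (T2). Contracting the tree edges that violate (T3) preserves both properties. By (T3), every branch is nonempty, and a branch with $j$ vertices spans at most $j$ nodes of $T$. The bags therefore have linear total size.

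\section{Splits and odd weightings}
\label{sec:splits}

Let $G$ be strongly connected with $n\ge2$. Let $F\subset V$ be nonempty, and suppose that all edges entering $F$ start at one vertex $z\notin F$. Define $G/F$ by contracting $F\cup\{z\}$ into $z$, and $G|F$ by contracting $V\setminus F$ into $z$. Both digraphs are strongly connected. If $V\neq F\cup\{z\}$, we call the replacement of $G$ by these two digraphs a \emph{split}. A split of $G^R$ is, after reversal, a split of $G$ at the set $V\setminus(F\cup\{z\})$.

If $G\setminus z$ is not strongly connected, any of its source components can serve as $F$. Repeated splitting therefore ends with digraphs that are $2$-vertex-connected or have two vertices. These are the \emph{pieces} of $G$. Up to isomorphism and edge multiplicities, they do not depend on the splits chosen~\cite{Lov87}, although our proofs do not need this fact.

We will perform many splits together. An \emph{elimination sequence} is a list $(F_1,z_1),\dots,(F_k,z_k)$ in which the sets $F_i$ partition $V\setminus\{s\}$, for some vertex $s$, and the following holds. Put $G^1=G$ and $G^{i+1}=G^i/F_i$. Then $z_i$ is a vertex of $G^i$ outside $F_i$, and all edges of $G^i$ entering $F_i$ start at $z_i$. The \emph{outputs} of the sequence are the digraphs $H^i=G^i|F_i$. They arise from $G$ by $k-1$ splits.

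Each edge of $G$ becomes a loop at exactly one step $i$. We call its copy in $H^i$ its \emph{main copy}. Every other edge of $H^i$ has the form $(v,z_i)$ and stands for an edge of $G^i$ from $v\in F_i$ to a vertex outside $F_i\cup\{z_i\}$. We call these \emph{shortcuts}, and keep only one for each $v$. The outputs thus have at most $2n$ vertices and $m+n$ edges in total.

The first assertion below is well known; see~\cite{ST,RST}. The second is the form we need.

\begin{lemma}
\label{lem:lift}
The digraph $G$ has an odd weighting if and only if every output $H^i$ has one. Given odd weightings of the outputs, we can compute one for $G$ in $O(m+n)$ time.
\end{lemma}
\begin{proof}
Let $w$ be an odd weighting of $G$. By induction, it suffices to find odd weightings of $G/F$ and $G|F$. For each $v\in F$, fix a path $P_v$ from $z$ to $v$ inside $F\cup\{z\}$. For each $a\notin F\cup\{z\}$, fix a path $Q_a$ from $a$ to $z$ that avoids $F$. Give each edge $(v,a)$ the weight $w(P_v)+w(v,a)$ in $G/F$, and the weight $w(v,a)+w(Q_a)$ in $G|F$. All other weights stay the same. A cycle of either digraph contains at most one modified edge. Inserting $P_v$ or $Q_a$ turns it into a cycle of $G$ with the same weight.

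Conversely, suppose that each $H^i$ has an odd weighting. For any $\pi:V(H^i)\to\{0,1\}$, adding $\pi(u)+\pi(v)$ to the weight of each edge $(u,v)$ preserves all cycle weights. In linear time we can thus arrange that a spanning tree directed away from $z_i$ has all weights $0$. Then every edge $(v,z_i)$ has weight $1$, so every simple path from $z_i$ to such a vertex $v$ has weight $0$.

Give each edge of $G$ the weight of its main copy. We show by downward induction that the resulting weighting of $G^i$ is odd. The digraph $G^{k+1}$ has no edges. A cycle of $G^i$ inside $F_i\cup\{z_i\}$ is a cycle of $H^i$, and a cycle that avoids $F_i$ is a cycle of $G^{i+1}$. Any other cycle follows a path $P$ from $z_i$ through $F_i$ to some vertex $v$, leaves $F_i\cup\{z_i\}$, and returns to $z_i$ without meeting $F_i$ again. Then $H^i$ has the shortcut $(v,z_i)$, so $P$ has weight $0$. The rest of the cycle is a cycle of $G^{i+1}$ and has weight $1$.
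\end{proof}

\section{Computing the pieces}
\label{sec:pieces}

In this section $G$ is strongly connected and $n\ge2$.

\subsection{A simple algorithm}

A vertex whose deletion destroys strong connectivity can be found in linear time~\cite{ILS}. We can split there and recurse. A split preserves the sum of $|V(H)|-1$ over the current digraphs $H$, so there are at most $n-2$ splits. Each digraph has at most $m$ edges, and the total time is $O(mn)$.

\subsection{Auxiliary graphs}

To do better, we perform all the splits shown by a dominator tree at once. Let $r$ be a vertex that is not a leaf of $D(s)$. Form the \emph{auxiliary graph} $G_r$ by contracting the subtree of each $c\in C(r)$ into $c$, and all vertices outside the subtree of $r$ into $r$. We again keep only one shortcut per vertex.

\begin{lemma}
\label{lem:aux}
The auxiliary graphs are the outputs of an elimination sequence. They can be built in $O(m+n)$ total time.
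\end{lemma}
\begin{proof}
List the pairs $(C(r),r)$ in bottom-up order. When $r$ is reached, the subtree of each child has been contracted into that child. By the parent property, every edge entering $C(r)$ now starts at $r$. So this is an elimination sequence, and its outputs are the graphs $G_r$.

Consider an edge $(u,v)$. If $v$ is an ancestor of $u$, its main copy lies in $G_v$. Otherwise it lies in $G_{d(v)}$. In either case, call this graph $G_r$. The head of the copy is $v$. Its tail is $r$ if $u=r$, and otherwise the child of $r$ that is an ancestor of $u$. We find these children in one traversal of $D(s)$, keeping the current root path in an array indexed by depth.

For the shortcuts, number $D(s)$ in preorder. For each $c$, compute bottom-up the smallest and largest number of a head of an edge whose tail is in the subtree of $c$. There is a shortcut $(c,d(c))$ exactly when one of these numbers lies outside the preorder interval of the subtree of $d(c)$.
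\end{proof}

Call a digraph \emph{flat from} $r$ if, for any two distinct vertices $c,v\ne r$, some path from $r$ to $v$ avoids $c$. Call it \emph{flat to} $r$ if its reverse is flat from $r$.

\begin{lemma}
\label{lem:flat1}
Each auxiliary graph $G_r$ is flat from $r$.
\end{lemma}
\begin{proof}
Let $c$ and $v$ be distinct children of $r$. Some path from $s$ to $v$ avoids $c$, and hence avoids every vertex dominated by $c$. Its image in $G_r$ is a walk from $r$ to $v$ that avoids $c$.
\end{proof}

Now let $H=G_r$. Build the auxiliary graphs of $H^R$ with start vertex $r$, reverse them, and denote the results by $H_q$. This second round does not undo the first.

\begin{lemma}
\label{lem:flat2}
Each $H_q$ is flat both from $q$ and to $q$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:flat1}, applied to $H^R$, shows that $H_q$ is flat to $q$. Let $c$ and $v$ be distinct children of $q$ in the dominator tree of $H^R$, and let $Z$ be the subtree of $c$. Since $H$ is flat from $r$, it has a path $P$ from $r$ to $v$ that avoids $c$. By the parent property in $H^R$, every edge of $H$ leaving $Z$ starts at $c$. As $v\notin Z$, the path $P$ avoids all of $Z$. Its image in $H_q$ is a walk from $q$ to $v$ that avoids $c$.
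\end{proof}

\subsection{Algorithm}

By Lemma~\ref{lem:flat2}, only $q$ can still separate $H_q$. One more round therefore suffices.

\algo{Algorithm \textsf{Pieces}: the pieces of a strongly connected digraph $G$}{
\item[Step 1:] Pick a vertex $s$. Build $D(s)$ and the auxiliary graphs $G_r$.
\item[Step 2:] For each $H=G_r$, build the dominator tree of $H^R$ from $r$ and the graphs $H_q$.
\item[Step 3:] For each $H_q$, find the strongly connected components $S_1,\dots,S_\ell$ of $H_q\setminus q$. For each $i$, output $H_q$ with all vertices outside $S_i$ contracted into $q$.
}

\begin{theorem}
\label{thm:pieces}
Algorithm \textsf{Pieces} computes the pieces of $G$ in $O(m+n)$ time. The digraph $G$ has an odd weighting if and only if all its pieces do. Odd weightings of the pieces can be combined into one for $G$ in $O(m+n)$ time.
\end{theorem}
\begin{proof}
If the $S_i$ are numbered in topological order, then $(S_1,q),\dots,(S_\ell,q)$ is an elimination sequence of $H_q$, and Step 3 produces its outputs. So every step consists of splits.

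An output of Step 3 is flat from and to $q$, because contracting vertices into $q$ preserves these properties. It therefore remains strongly connected when a vertex other than $q$ is deleted. Deleting $q$ leaves the strongly connected graph on $S_i$. Hence no further split is possible.

Each step takes linear time, by Lemma~\ref{lem:aux} and~\cite{Tar}, and increases the total size by at most a constant factor. The statements on weightings follow by applying Lemma~\ref{lem:lift} to each step.
\end{proof}

\section{Braces and trisectors}
\label{sec:braces}

To treat the pieces we pass to bipartite graphs. The facts in this section are mostly standard~\cite{LP} or variants of lemmas in~\cite{RST}. Apart from the structure theorem, we prove them in the forms we need.

\subsection{Pfaffian signings}

Let $B$ be a simple bipartite graph with classes $U$ and $W$ and a perfect matching $M$. A \emph{signing} is a map $\sigma:E(B)\to\{0,1\}$. It defines a matrix with rows $U$ and columns $W$, whose entry is $(-1)^{\sigma(uw)}$ for each edge $uw$ and zero elsewhere. The signing is \emph{Pfaffian} if all perfect matchings contribute the same sign to the determinant. We call $B$ Pfaffian if it has such a signing. Directing an edge from $U$ to $W$ exactly when its value is $0$ identifies Pfaffian signings with Pfaffian orientations.

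A cycle $Q$ is \emph{central} if $B\setminus V(Q)$ has a perfect matching. Exchanging a matching along a cycle $Q$ of length $2\ell$ multiplies its term by $(-1)^{\ell+1+\sigma(Q)}$. So $\sigma$ is Pfaffian if and only if
\begin{equation}
\label{eq:pf}
\sigma(Q)\equiv |Q|/2+1 \pmod 2
\end{equation}
for all central cycles $Q$. It suffices to require this for the $M$-alternating cycles. \emph{Switching} at a vertex flips $\sigma$ on all incident edges, and preserves~\eqref{eq:pf}.

For a digraph $G$ without parallel edges, let $B(G)$ have vertices $v^+$ and $v^-$ for each $v\in V$. Its edges are the \emph{matching edges} $v^+v^-$, and an edge $u^+v^-$ for each $(u,v)\in E$. Every pair $(B,M)$ arises in this way, and alternating cycles correspond to cycles of $G$. By~\eqref{eq:pf}, $\sigma$ is Pfaffian if and only if the weighting
\begin{equation}
\label{eq:w}
w(u,v)=1+\sigma(u^+v^-)+\sigma(v^+v^-)
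\end{equation}
is odd. Every weighting has this form for some $\sigma$.

A \emph{square} is a set of two vertices from $U$ and two from $W$; no edges are required. We call $B$ a \emph{brace} if $|U|=|W|=h\ge3$ and the deletion of any square leaves a graph with a perfect matching. By Hall's theorem, the last condition is equivalent to
\begin{equation}
\label{eq:hall}
|P|+|Q|\le h-2\quad\text{for all nonempty $P\subseteq U$, $Q\subseteq W$ with no edge between them.}
\end{equation}
In particular, a brace is connected and has minimum degree at least three. If $G$ is $2$-vertex-connected, then $B(G)$ is a brace. Indeed, a violation of~\eqref{eq:hall} gives two disjoint nonempty subsets of $V$ that together miss at most one vertex, with no edge from the first to the second.

\begin{lemma}
\label{lem:full}
If $X$ is a square in a brace $B$, then each component $Y$ of $B\setminus X$ has a perfect matching and satisfies $N(Y)=X$.
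\end{lemma}
\begin{proof}
The first claim holds because $B\setminus X$ has a perfect matching. Let $X\cap U=\{u,u'\}$. If $u$ has no neighbor in $Y$, then $P=U\setminus(Y\cup\{u'\})$ and $Q=Y\cap W$ violate~\eqref{eq:hall}. The other vertices of $X$ are symmetric.
\end{proof}

\begin{lemma}
\label{lem:part}
Let $B$ be a brace and $P$ a set of more than four vertices. Suppose that the remaining vertices are partitioned into sets $I_j$ with $N(I_j)\subseteq X_j\subseteq P$, where each $X_j$ is the vertex set of a $4$-cycle. Then $B[P]$ is a brace. If $B$ is Pfaffian, so is $B[P]$.
\end{lemma}
\begin{proof}
Each $I_j$ is a union of components of $B\setminus X_j$, and so has a perfect matching. Thus $P$ has equally many vertices in both classes, and central cycles of $B[P]$ are central in $B$.

Let $X\subseteq P$ be a square, and take a perfect matching of $B\setminus X$. Among the vertices of $X_j$ that are matched into $I_j$, equally many lie in each class. Matching them to each other along the $4$-cycle, for every $j$, gives a perfect matching of $B[P]\setminus X$.
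\end{proof}

\begin{lemma}
\label{lem:glue}
Let $B_1$ and $B_2$ be braces whose intersection is a $4$-cycle $Q$, each with a Pfaffian signing. After switching $B_2$ at suitable vertices of $Q$, the signings agree on $Q$ and form a Pfaffian signing of $B_1\cup B_2$.
\end{lemma}
\begin{proof}
The cycle $Q$ is central in both braces, so both signings have sum $1$ on it. They can therefore be made to agree by switching. Choose a perfect matching consisting of two edges of $Q$ and perfect matchings of $B_1\setminus V(Q)$ and $B_2\setminus V(Q)$. The two corresponding digraphs share just two vertices $a,b$ and the edges $(a,b)$ and $(b,a)$. Each has an odd weighting $w$ given by~\eqref{eq:w}.

A cycle that lies in neither digraph consists of a path from $a$ to $b$ in one and a path from $b$ to $a$ in the other. These paths have weights $1+w(b,a)$ and $1+w(a,b)$. Their sum is $w(a,b)+w(b,a)=1$.
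\end{proof}

\subsection{Trisectors}

A \emph{trisector} of a brace is a square whose deletion leaves at least three components. We use the following part of the structure theorem. The Heawood graph mentioned in it has $14$ vertices and no $4$-cycle.

\begin{theorem}[Robertson, Seymour and Thomas~\cite{RST}; McCuaig~\cite{McC}]
\label{thm:rst}
A Pfaffian brace is planar, is the Heawood graph, or has a trisector.
\end{theorem}

\begin{lemma}
\label{lem:pf}
Let $B$ be a Pfaffian brace.
\begin{enumerate}
\item[(a)] $B$ has no $K_{2,3}$ subgraph.
\item[(b)] Every separation $(I,S,J)$ of order at most three has $|I|\le1$ or $|J|\le1$.
\item[(c)] If $X$ is a trisector, then adding the missing edges of the $4$-cycle on $X$ gives a Pfaffian brace.
\item[(d)] If $X$ is a trisector, then no vertex outside $X$ has two neighbors in $X$. Each component of $B\setminus X$ has at least four vertices.
\end{enumerate}
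\end{lemma}
\begin{proof}
(a) Every $4$-cycle is central and so has sum $1$. The three $4$-cycles of a $K_{2,3}$ cover each edge twice, so their sums add up to $0$, a contradiction.

(b) Suppose that $|I|,|J|\ge2$. If $I$ or $J$ lies in one class, two of its vertices form a $K_{2,3}$ with $S$. So both meet both classes. Applying~\eqref{eq:hall} to $(I\cap U,J\cap W)$ and to $(J\cap U,I\cap W)$ gives $|S|\ge4$.

(c) Write $X=\{u,u',z,z'\}$ with $u,u'\in U$, and suppose that $uz$ is missing. It suffices to add this one edge. We claim that every central cycle $Q$ of $B\setminus\{u,z\}$ is central in $B$.

Take a perfect matching $M$ of $B\setminus\{u,z\}$ that alternates on $Q$. By Lemma~\ref{lem:full}, $M$ matches $u'$ and $z'$ either to each other or both into one component $Y_0$ of $B\setminus X$. If $Q$ avoids $X$, it lies in one component. Otherwise it meets at most two components, and these include $Y_0$ if $Y_0$ exists. In either case, some component $Y$ avoids $Q$ and is matched within itself by $M$.

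Let $y\in Y$ be a neighbor of $u$. A perfect matching of $B\setminus\{u,u',y,z'\}$ must match $z$ into $Y$. Together with $uy$, it yields a perfect matching of $Y\cup\{u,z\}$. Substituting this for the edges of $M$ in $Y$ proves the claim.

A Pfaffian signing of $B$ therefore restricts to one of $B\setminus\{u,z\}$. All perfect matchings that use the new edge then have a common sign. We choose $\sigma(uz)$ so that this agrees with the sign of the old matchings.

(d) A vertex with two neighbors in $X$ would form a $K_{2,3}$ in the graph from (c). The bound on the size now follows from Lemma~\ref{lem:full}.
\end{proof}

A separation of order at most four can divide a trisector. The next lemma shows that it then cuts off very little.

\begin{lemma}
\label{lem:cross}
Let $X$ be a trisector of a Pfaffian brace $B$. Let $(I,S,J)$ be a separation of order at most four such that $I$ and $J$ both meet $X$.
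\begin{enumerate}
\item[(a)] If $|I\cap X|=1$, then $I$ has at most one vertex in each component of $B\setminus X$.
\item[(b)] One of $I$ and $J$ has at most five vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:full}, $S$ meets every component $Y$ of $B\setminus X$. So there are three or four components, and $|S\cap(Y\cup X)|\le2$ for each. Moreover,
\[
N(I\cap Y)\subseteq \bigl(S\cap(Y\cup X)\bigr)\cup(I\cap X).
\]
Whenever the right side has at most three vertices, Lemma~\ref{lem:pf}(b) gives $|I\cap Y|\le1$. This proves (a). It also proves (b) if $|I\cap X|=1$ or, by symmetry, $|J\cap X|=1$.

Otherwise $|I\cap X|=|J\cap X|=2$ and $S\cap X=\emptyset$. Some component $Y$ contains only one vertex of $S$. Then $|I\cap Y|\le1$ and $|J\cap Y|\le1$, so $|Y|\le3$. This contradicts Lemma~\ref{lem:pf}(d).
\end{proof}

\begin{corollary}
\label{cor:nested}
If $X$ and $X'$ are trisectors of a Pfaffian brace $B$, then $X'$ meets at most one component of $B\setminus X$.
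\end{corollary}
\begin{proof}
Otherwise, by Lemma~\ref{lem:full}, $X$ meets every component of $B\setminus X'$. One such component $I$ contains exactly one vertex $x$ of $X$. By Lemma~\ref{lem:cross}(a), $I$ induces a star with center $x$. But $I$ has a perfect matching and at least four vertices, a contradiction.
\end{proof}

\section{Computing the trisectors}
\label{sec:tri}

Let $B$ be a brace, and let $(T,\beta)$ be a tree decomposition of $B$ from Theorem~\ref{thm:lean}.

\subsection{Auxiliary graphs}

For a node $t$, a \emph{group} is the union of all branches at $t$ that have a given adhesion $S$. The group is \emph{light} if it has at most $25$ vertices, and \emph{heavy} otherwise. The \emph{auxiliary graph} $A_t$ is obtained from $B$ by replacing each heavy group with new vertices, called \emph{markers}, that are adjacent to exactly the vertices of $S$. We use one marker if the group is a single branch, and two otherwise. The bag $\beta(t)$ and the light groups are kept.

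\begin{lemma}
\label{lem:sound}
If a square $X$ of $B$ lies in $A_t$ and $A_t\setminus X$ has at least three components, then $X$ is a trisector of $B$.
\end{lemma}
\begin{proof}
Assign each branch of a heavy group to one of the group's markers, so that every marker gets at least one. Expanding the markers turns the components of $A_t\setminus X$ into a partition of $V(B)\setminus X$ into nonempty sets with no edges between them.
\end{proof}

For the converse, assume until the end of this subsection that $B$ is Pfaffian, and fix a trisector $X$.

\begin{lemma}
\label{lem:branch}
Let $S$ be an adhesion. At most five components of $B\setminus S$ are single vertices. Every other component $K$ has $N(K)=S$.
\end{lemma}
\begin{proof}
The single vertices have neighborhoods of size at least three in $S$, and these are distinct by Lemma~\ref{lem:pf}(a). Suppose that $N(K)\ne S$. Then $|N(K)|\le3$. Outside $K\cup N(K)$ there is a vertex of $S$, and also a vertex of the branch opposite to $K$. So $|K|=1$ by Lemma~\ref{lem:pf}(b).
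\end{proof}

Call a node $t$ \emph{good} if every branch at $t$ that meets $X$ has at most five vertices. Any node whose bag contains $X$ is good.

\begin{lemma}
\label{lem:good}
There is a good node. At a good node, every heavy group avoids $X$, and the vertices of its adhesion outside $X$ lie in a single component of $B\setminus X$.
\end{lemma}
\begin{proof}
Direct a tree edge towards one of its branches if that branch meets $X$ and has more than five vertices. By Lemma~\ref{lem:cross}(b), no edge gets both directions. So some node has no outgoing edge, and this node is good.

Consider a heavy group with adhesion $S$ at a good node. Its branches that meet $X$ have at most $20$ vertices in total, so its other branches have at least six. By Lemma~\ref{lem:branch}, these include a component $K$ of $B\setminus S$ with $N(K)=S$. As $K$ avoids $X$, one component $Y$ of $B\setminus X$ contains $K$ and $S\setminus X$.

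Suppose that a branch $I$ of the group contains some $x\in X$. Each component of $B\setminus X$ other than $Y$ avoids $S$ and contains a neighbor of $x$, and so lies in $I$. There are at least two such components, each with at least four vertices. This contradicts $|I|\le5$.
\end{proof}

Let $t$ be good. Lemma~\ref{lem:good} shows that $X$ lies in $A_t$, and that no marker joins different components of $B\setminus X$. Call such a component \emph{visible} if it has a vertex in $A_t$. Paths through a heavy group can be rerouted through a marker, so each visible component gives exactly one component of $A_t\setminus X$.

The remaining components of $A_t\setminus X$ are single markers with adhesion contained in $X$. By Lemma~\ref{lem:full}, this adhesion equals $X$, and every component of $A_t\setminus X$ has neighborhood $X$. A component of $B\setminus X$ that is not visible lies in a heavy group with adhesion $X$.

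\begin{lemma}
\label{lem:three}
For some good node $t$, the graph $A_t\setminus X$ has at least three components.
\end{lemma}
\begin{proof}
Suppose that a good node $t$ gives at most two components. Then some component of $B\setminus X$ is not visible, so $t$ has a heavy group with adhesion $X$. By (T3), $\beta(t)$ properly contains $X$, so some component is visible. It follows that exactly one component is visible and that the group has one marker. The group is therefore a single branch, and it contains all components of $B\setminus X$ but one.

Move to the neighbor $t'$ in the direction of this branch. It is good, since its bag contains $X$. If it also gives at most two components, repeat. The branch at $t'$ towards $t$ contains only one component of $B\setminus X$, whereas the branch we follow contains at least two. So we never move back, and the process stops.
\end{proof}

\begin{lemma}
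\label{lem:small}
If $t$ is good, then all components of $A_t\setminus X$, with at most one exception, have at most $c=10^4$ vertices.
\end{lemma}
\begin{proof}
By (T2), at most one component of $B\setminus X$ has five or more vertices in $\beta(t)$. Let $Q$ be a component of $A_t\setminus X$ with at most four vertices in $\beta(t)$. Put $R=(Q\cap\beta(t))\cup X$, so that $|R|\le8$.

Each marker in $Q$ has its adhesion inside $R$, so $Q$ contains at most $2\cdot2^8$ markers. The light groups that meet $X$ contribute at most $100$ vertices. Any other vertex of $Q\setminus\beta(t)$ lies in a component $K$ of $B\setminus S$, inside a light group with adhesion $S$ that avoids $X$. Then $K\subseteq Q$ and $N(K)\subseteq R$.

At most $2^8$ such components are single vertices, since their neighborhoods are distinct. For the others, Lemma~\ref{lem:branch} gives $S\subseteq R$, so they lie in at most $2^8$ light groups. In total, $|Q|\le4+100+(2+1+25)\cdot2^8<c$.
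\end{proof}

\subsection{Algorithm}

\algo{Algorithm \textsf{Trisectors}: the trisectors of a brace $B$}{
\item[Step 1:] Compute $(T,\beta)$ by Theorem~\ref{thm:lean}, and build all graphs $A_t$.
\item[Step 2:] In each $A_t$, list the connected sets $Q$ of at most $c$ vertices for which $N(Q)$ is a square of $B$.
\item[Step 3:] Report a square $X$ if some $A_t$ has two distinct listed sets $Q,Q'$ with neighborhood $X$, and also a vertex outside $Q\cup Q'\cup X$.
}

\begin{theorem}
\label{thm:tri}
On any brace, Algorithm \textsf{Trisectors} runs in linear time and reports only trisectors. On a Pfaffian brace, it reports all of them.
\end{theorem}
\begin{proof}
A listed set $Q$ is a component of $A_t\setminus N(Q)$, so every reported square is a trisector by Lemma~\ref{lem:sound}. If $B$ is Pfaffian, Lemmas~\ref{lem:three} and~\ref{lem:small} show that none is missed.

The time analysis does not assume that $B$ is Pfaffian. Root $T$. Subtree sums give the sizes of all branches, and radix sorting the adhesions gives the groups. A light group spans a bounded number of nodes, and its vertices have bounded degree, so it can be copied into $A_t$ in constant time. Place each edge of $B$ in the highest bag containing both its ends. It occurs in another bag only if it lies in the adhesion to that bag's parent, and there are at most six such edges per node. All graphs $A_t$ are therefore built in linear total time.

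Every vertex of a set listed in Step 2 has degree at most $c+3$. Exhaustive search among such vertices finds the sets containing a given vertex in constant time. In Step 3, one radix sort of the tuples $(t,N(Q),Q)$ removes duplicates and brings together the sets with equal neighborhoods.
\end{proof}

\section{Pfaffian signings and even cycles}
\label{sec:main}

A planar bipartite graph has a Pfaffian signing. It can be found in linear time by computing an embedding~\cite{HT} and applying Kasteleyn's construction along a spanning tree of the dual~\cite{Kas,LP}. The next algorithm cuts a Pfaffian brace into planar graphs.

\algo{Algorithm \textsf{Signing}: a Pfaffian signing of a brace $B$}{
\item[Step 1:] If $B$ has at most $14$ vertices, solve the problem by exhaustive search and stop.
\item[Step 2:] Let $\mathcal X$ be the output of \textsf{Trisectors}. Form $B^+$ from $B$ by completing each $X\in\mathcal X$ to a $4$-cycle between the two classes. Form $B^*$ by completing each $X\in\mathcal X$ to a clique.
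\item[Step 3:] Apply Theorem~\ref{thm:lean} to $B^*$. Delete the tree edges whose adhesion is in $\mathcal X$. For each remaining subtree, call the union of its bags a \emph{part}.
\item[Step 4:] If $B^+[P]$ is nonplanar for some part $P$, report that $B$ is not Pfaffian and stop.
\item[Step 5:] Find a Pfaffian signing of each $B^+[P]$. Combine them by Lemma~\ref{lem:glue}, visiting the parts in top-down order and switching only in the new part. Return the restriction to $B$.
}

\begin{lemma}
\label{lem:yes}
A signing returned in Step 5 is Pfaffian.
\end{lemma}
\begin{proof}
The graph $B^+$ is a brace. The parts form a tree decomposition of it in which every adhesion is the vertex set of a $4$-cycle. By (T3), every part has more than four vertices. Lemma~\ref{lem:part} shows that each part induces a brace, and so does the union of the parts visited at any moment. Hence Lemma~\ref{lem:glue} applies at each stage, and we obtain a Pfaffian signing of $B^+$. Every perfect matching of $B$ is one of $B^+$, so the restriction is Pfaffian.
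\end{proof}

\begin{lemma}
\label{lem:display}
If $B$ is Pfaffian and $X\in\mathcal X$, then each part meets at most one component of $B\setminus X$.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:nested}, the components of $B\setminus X$ and $B^*\setminus X$ have the same vertex sets. Since $X$ is a clique of $B^*$, the nodes whose bags contain $X$ form a nonempty subtree $T_X$. By (T1), all edges of $T_X$ have adhesion $X$, so Step 3 deletes them.

Let $t\in T_X$. Its bag meets at most one component of $B\setminus X$. Otherwise a separation with middle set $X$ would have five vertices of the bag on each side, contrary to (T2).

Now consider a branch at $t$ whose tree edge is not in $T_X$. Any component $Y$ that meets this branch also meets $\beta(t)$. Otherwise $Y$ would lie inside the branch, and the adhesion would contain $N(Y)=X$. Thus, after the edges of $T_X$ are deleted, the bags of each remaining subtree together meet at most one component.
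\end{proof}

\begin{lemma}
\label{lem:no}
If $B$ is Pfaffian, then $B^+[P]$ is planar for every part $P$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:tri}, $\mathcal X$ is the set of all trisectors of $B$. Add their $4$-cycles one at a time. By Corollary~\ref{cor:nested}, each $X\in\mathcal X$ remains a trisector, so $B^+$ is Pfaffian by Lemma~\ref{lem:pf}(c). By Lemma~\ref{lem:part}, $B^+[P]$ is a Pfaffian brace.

Suppose that $B^+[P]$ has a trisector $X'$. Let $X$ be the adhesion between $P$ and a neighboring part. We claim that $X$ meets at most one component of $B^+[P]\setminus X'$. Two vertices of $X$ in different components would be opposite on the $4$-cycle on $X$, and the other two would belong to $X'$. This contradicts Lemma~\ref{lem:pf}(d) for $B^+[P]$.

Consequently, paths outside $P$ cannot join different components of $B^+[P]\setminus X'$. So $X'$ is a trisector of $B$, and $P$ meets at least three components of $B\setminus X'$. This contradicts Lemma~\ref{lem:display}.

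By Theorem~\ref{thm:rst}, $B^+[P]$ is planar or is the Heawood graph. If $P$ is the only part, it has more than $14$ vertices. Otherwise it contains a $4$-cycle. In both cases it is planar.
\end{proof}

\begin{lemma}
\label{lem:time}
Algorithm \textsf{Signing} takes time linear in the size of $B$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:tri}, $\mathcal X$ is found in linear time, so $B^+$ and $B^*$ have linear size. Step 3 takes linear time by Theorem~\ref{thm:lean} and radix sorting. Each part shares only four vertices and four edges with its parent, so the graphs $B^+[P]$ have linear total size. Testing, signing and switching each of them takes time linear in its own size.
\end{proof}

\begin{theorem}
\label{thm:main}
For a digraph $G$ with $n$ vertices and $m$ edges, the following tasks take deterministic $O(m+n)$ time.
\begin{enumerate}
\item[(a)] Finding an odd weighting of $G$, or deciding that none exists.
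\item[(b)] Deciding whether a given weighting $w$ has a cycle of even weight. In particular, this includes deciding whether $G$ has a directed cycle of even length.
\end{enumerate}
\end{theorem}
\begin{proof}
Edges between strongly connected components lie on no cycle, so we may assume that $G$ is strongly connected and $n\ge2$.

(a) Compute the pieces by Theorem~\ref{thm:pieces}. Merge their parallel edges, which will all receive the same weight. A piece with two vertices has an obvious odd weighting. For every other piece $H$, run \textsf{Signing} on the brace $B(H)$. By Lemmas~\ref{lem:yes}, \ref{lem:no} and~\ref{lem:time} and equation~\eqref{eq:w}, this finds an odd weighting of $H$ in linear time if there is one. Theorem~\ref{thm:pieces} then gives the answer for $G$.

(b) If $G$ has no odd weighting, then $w$ has an even cycle. Otherwise let $w^*$ be odd, and put $\delta=w+w^*$. Then $w$ is odd if and only if every cycle has $\delta$-weight $0$.

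Fix a spanning tree directed away from a vertex $s$, and let $\pi(v)$ be the $\delta$-weight of its path to $v$. If $\delta(u,v)=\pi(u)+\pi(v)$ for every edge, then all cycles have $\delta$-weight $0$. Conversely, if all cycles have $\delta$-weight $0$, so do all closed walks. By strong connectivity, all walks from $s$ to a given vertex then have equal weight, and the identity holds for every edge. Checking it takes linear time.
\end{proof}

A real square matrix is \emph{sign-nonsingular} if every real matrix with the same pattern of positive, negative and zero entries is nonsingular. Equivalently, the expansion of its determinant has a nonzero term, and all nonzero terms have the same sign~\cite{BMQ}. We represent a matrix by the bipartite graph of its nonzero entries.

\begin{corollary}
\label{cor:polya}
Consider a bipartite graph with $n$ vertices in each class and $m$ edges. Given a perfect matching, the following tasks take deterministic $O(m+n)$ time. Without one, they take deterministic $(m+n)^{1+o(1)}$ time.
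\begin{enumerate}
\item[(a)] Finding a Pfaffian orientation, if there is one.
\item[(b)] Changing signs in its $0/1$ matrix so that the determinant equals the original permanent, if this is possible.
\item[(c)] Deciding whether a matrix with this graph is sign-nonsingular.
\end{enumerate}
\end{corollary}
\begin{proof}
A maximum matching can be found in deterministic $(m+n)^{1+o(1)}$ time~\cite{flow}. If it is not perfect, all three tasks are trivial. Otherwise write the graph as $B(G)$ and use~\eqref{eq:w}. Theorem~\ref{thm:main}(a) gives (a). It also gives (b), after negating one row if the common sign of the terms is negative. Theorem~\ref{thm:main}(b) gives (c).
\end{proof}

\section{Concluding remarks}

Three rounds of contractions reduce a digraph to its $2$-vertex-connected pieces, and two tree decompositions reduce each Pfaffian piece to planar graphs or the Heawood graph. Together they solve the even directed cycle problem in optimal time. Algorithm \textsf{Pieces} needs only dominators and strong components. The hidden constants in Section~\ref{sec:tri} and in Theorem~\ref{thm:lean} are very large, however, and a practical way to list trisectors would be of interest.

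Our algorithm decides whether an even cycle exists, but does not in general exhibit one. We do not know whether one can always be found in linear time. Finding a shortest even cycle is in randomized polynomial time by algebraic methods~\cite{BHK}, and it is natural to ask whether that problem also has a near-linear-time algorithm.

\end{document}
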